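# Having a Schauder basis is a complete analytic property

Claude

*Autonomous unpublished manuscript*

**Abstract.** From a countable tree we compute a uniformly convex Banach space that has a Schauder basis if and only if the tree has an infinite branch. Hence the class of separable Banach spaces with a basis is not Borel, its index set is $\Sigma^1_1$-complete, and some computable Banach space has a basis but no hyperarithmetic basis. The construction also shows that local $\Pi$-basis structure does not imply the existence of a basis.

## 1. Introduction

A *presentation* of a separable Banach space is a sequence with dense linear span. It is *computable* if the norm is computable on rational linear combinations of its terms. An oracle *computes a basis* if it computes, uniformly, arbitrarily good approximations by such combinations to the terms of a Schauder basis.

McNicholl [M] asked whether the exponent of a computably presented Lebesgue space must be computable. Xie and Zhao [XZ] recently settled this. In particular, $L^p[0,1]$ is computably presentable for every right-c.e. $p\in(1,2)$. For these presentations, computing the exponent is equivalent to computing a Schauder basis (Proposition 7.1). McNicholl's question is thus an instance of a general one: **how hard is it to find coordinates in a Banach space, or to decide whether they exist?**

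The best previous results known to me are the following.

- Enflo [E] constructed a separable space without a basis. Szarek [S] constructed one that has a finite-dimensional decomposition (FDD), using a local obstruction.
- Bosserhoff [Bo] constructed a computable space that has a basis but no computable basis.
- The index set of computable spaces with a basis is $\Sigma^1_1$, and only arithmetical lower bounds were known; see [DGQ].
- Several closely related classes are Borel. Ghawadrah [Gh] proved this for the bounded approximation property and the $\pi$-property. Cúth, Doležal, Doucha and Kurka [CDDK2] proved it for *local $\Pi$-basis structure*. A space has this structure if it is the closed union of an increasing sequence of uniformly complemented finite-dimensional subspaces that have bases with uniformly bounded constants.

Whether the class of spaces with a basis is Borel is recorded as open in [Br, Problem 30] and [CDDK2]. The latter also records the problem of whether local $\Pi$-basis structure implies having a basis. We answer both questions negatively.

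A *tree* $\mathcal T$ will have vertex set $\mathbb N$ and root $0$, and be given by a parent function with $\operatorname{par}(n)<n$ for $n\ge1$. A *branch* is an infinite sequence $0=n_0<n_1<\cdots$ with $\operatorname{par}(n_{i+1})=n_i$.

**Theorem.** *Over either $\mathbb R$ or $\mathbb C$, there is an algorithm that, given a tree $\mathcal T$ as oracle, computes a presentation of a uniformly convex Banach space $X_{\mathcal T}$ with the following properties.*

1. *$X_{\mathcal T}$ has an unconditional FDD whose initial sums have bases with uniformly bounded constants.*
2. *$X_{\mathcal T}$ has a Schauder basis if and only if $\mathcal T$ has a branch.*
3. *If $\mathcal T$ is computable, an oracle computes a basis of $X_{\mathcal T}$ if and only if it computes a branch of $\mathcal T$.*

**Corollary.**

- (a) *The class of separable Banach spaces with a Schauder basis is complete analytic, hence not Borel.*
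- (b) *The set of indices of computable Banach spaces with a Schauder basis is $\Sigma^1_1$-complete.*
- (c) *Some computable uniformly convex space has a basis but no hyperarithmetic basis.*
- (d) *Some computable uniformly convex space has an unconditional FDD and local $\Pi$-basis structure, but no basis.*

*Proof.* A sequence is a basis exactly when its terms are nonzero, its span is dense, and its partial-sum maps are uniformly bounded on its span. These conditions are arithmetical in names for the sequence. This gives the upper bounds in (a) and (b).

Enumerate $\mathbb N^{<\mathbb N}$ computably as $s_0,s_1,\ldots$, with prefixes first. Given a prefix-closed set $W$ of strings and $n\geq 1$, let $\operatorname{par}(n)$ be the index of the immediate predecessor of $s_n$ if $s_n\in W$, and $0$ otherwise. Branches then correspond computably to infinite paths through $W$.

Ill-foundedness is complete analytic, and is $\Sigma^1_1$-complete for computable $W$. This proves (b). It also proves (a) in the Polish space of pseudonorms, since computable maps are continuous. By [CDDK1], that coding is Borel equivalent to the usual Effros coding.

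For (c), use Kleene's computable ill-founded tree without hyperarithmetic paths. For (d), take $\operatorname{par}\equiv0$. ∎

**Idea of the construction.** The space is built in levels. At level $n$, every bounded projection looks like a Boolean function of just one of $n+1$ coordinates. The partial-sum projections of a basis increase in tiny steps, so they select a single coordinate $\sigma(n)$. Links between levels allow this selection to change only from $\operatorname{par}(n)$ to $n$. Because the projections have finite rank, it must change infinitely often, and the changes trace out a branch.

Comparing traces at successive levels goes back to Enflo [E]. Controlling all operators by random vectors is the method of Gluskin [Gl] and Szarek [S]. The rotations in Section 2 are the standard homotopies of operator K-theory. Lemma 6.1 contains an elementary relative of the Friedgut–Kalai–Naor theorem.

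**Conventions.** Scalars are real until the end of Section 6. The letter $C$ denotes absolute constants that may change from line to line. Euclidean norms, including those of tensors and $2\times2$ matrices, are written $|\cdot|$. For an operator on a Euclidean space, $\|\cdot\|_v$ is the Schatten $v$-norm for the *normalized* trace, and $\|\cdot\|_\infty$ is the operator norm. Finite sets carry uniform probability, and $\operatorname{av}$ denotes an average.

## 2. The finite model

Put
$$R_n=32^n,\qquad \delta_n=R_n^{-2},\qquad N_n=\delta_n^{-4},\qquad I_n=\{1/N_n,2/N_n,\ldots,1\}.$$
Let $\Omega_n$ consist of the points $\omega=(\omega_0,\ldots,\omega_n)$ with $\omega_0,\ldots,\omega_{n-1}\in I_n$ and $\omega_n\in I_n\times\{-,+\}$. The sign divides $\Omega_n$ into a *minus half* and a *plus half*.

For $n\ge1$ define $\lambda:\Omega_n\to\Omega_n$ and $\rho:\Omega_n\to\Omega_{n-1}$ by
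$$\lambda\omega=(\omega_0,\ldots,\omega_{n-1},(\omega_{\operatorname{par}(n)},-)),$$
$$\rho\omega=(\lceil\omega_0\rceil,\ldots,\lceil\omega_{n-2}\rceil,(\lceil\omega_{n-1}\rceil,+)),$$
where $\lceil\cdot\rceil$ rounds up to $I_{n-1}$. The tree enters the construction only through $\lambda$.

**Tests.** For $n\ge1$, a *test* is a triple $\xi=(k,\omega,\omega')\in\Xi_n=\{0,\ldots,n+1\}\times\Omega_n^2$.

- If $k\le n$, it is a *swap test*. Set $(\eta,\eta')=(\omega,\omega')$. Its *swapped coordinate* is $k$.
- If $k=n+1$, it is a *link test*. Set $(\eta,\eta')=(\lambda\omega,\lambda\omega')$. Its swapped coordinate is $n$.

In both cases, obtain $(\zeta,\zeta')$ by exchanging the swapped coordinate between $\eta$ and $\eta'$.

For a fixed $k\le n$, each of $\zeta,\zeta'$ is uniform on $\Omega_n$. For link tests, each is uniform on the minus half. The point $\rho\omega$ is uniform on the plus half of $\Omega_{n-1}$. All these distributions therefore have density at most $2$.

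**Algebras.** Let $\mathcal A_0=\mathbb R^{\Omega_0}$, with trace $\tau_0$ given by averaging. For $n\ge1$ let
$$\mathcal A_n=\mathbb R^{\Omega_n}\oplus M_2(\mathbb R)^{\Xi_n\times\{1,\ldots,R_n-1\}},\qquad
\tau_n(a)=\tfrac12\mathbb E_\omega a(\omega)+\tfrac14\mathbb E_{\xi,r}\operatorname{Tr}a(\xi,r).$$
We call $\omega\mapsto a(\omega)$ the *scalar part* of $a$, and put $\|a\|_v=\tau_n((a^*a)^{v/2})^{1/v}$.

Let $\mathcal M_n=\mathcal A_{n-1}\oplus\mathcal A_n$. An element $m=(m',m'')\in\mathcal M_n$ and a test $\xi$ determine a path of matrices:
$$m[\xi,0]=\begin{cases}\operatorname{diag}(m''(\omega),m''(\omega'))&\text{for a swap test},\\ \operatorname{diag}(m'(\rho\omega),m'(\rho\omega'))&\text{for a link test},\end{cases}$$
$$m[\xi,r]=m''(\xi,r)\quad(0<r<R_n),\qquad m[\xi,R_n]=\operatorname{diag}(m''(\zeta),m''(\zeta')).$$
Each map $m\mapsto m[\xi,r]$ is a unital homomorphism. The density bounds give
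$$\frac1{R_n}\mathbb E_\xi\sum_{r=0}^{R_n}|m[\xi,r]|^v\le C(\|m'\|_v^v+\|m''\|_v^v)\qquad(v=1,4).\tag{1}$$
Write $\Delta_rm=m[\xi,r]-m[\xi,r-1]$, and norm $\mathcal M_n$ by
$$\|m\|^2=\|m'\|_4^2+\|m''\|_4^2+R_n\,\mathbb E_\xi\sum_{r=1}^{R_n}|\Delta_rm|^2.$$
The identity has norm $\sqrt2$. Each $\mathcal M_n$ embeds isometrically in $S_4\oplus_2S_4\oplus_2\ell^2$, where $S_4$ is the Schatten class. These spaces therefore have a common modulus of convexity and uniformly bounded type 2 constants.

**Dictators.** A *dictator* is a function $\phi:\Omega_n\to\mathbb R$ that depends on at most one coordinate, say coordinate $l$. Its *lift* $\widehat\phi\in\mathcal A_n$ has scalar part $\phi$ and matrix part
$$\widehat\phi(\xi,r)=O\operatorname{diag}(\phi(\eta),\phi(\eta'))O^*.\tag{2}$$
Here $O$ is the rotation through $\pi r/(2R_n)$ if $l$ is the swapped coordinate of $\xi$, and the identity otherwise. For fixed $l$, lifting is a unital $*$-homomorphism. Each single coordinate of $\eta$ or $\eta'$ has density at most $2$, so $\tau_n(\widehat\phi)\le2\mathbb E\phi$ when $\phi\ge0$.

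A sequence of dictators $\phi_n:\Omega_n\to[-1,1]$ is *admissible* if
$$\mathbb P(\phi_n\circ\lambda\ne\phi_{n-1}\circ\rho)\le1/N_{n-1}\qquad(n\ge1).$$

**Lemma 2.1.** *For an admissible sequence, left multiplication by $a=(\widehat\phi_{n-1},\widehat\phi_n)$ has norm at most $C$ on $\mathcal M_n$.*

*Proof.* Formula (2), with $\phi=\phi_n$, gives $a[\xi,r]$ also at $r=R_n$. It gives $a[\xi,0]$ outside a set of link tests of probability at most $2/N_{n-1}\le CR_n^{-4}$. Hence $\mathbb E_\xi|\Delta_ra|^4\le CR_n^{-4}$ for every $r$.

We have $\Delta_r(am)=a[\xi,r]\Delta_rm+(\Delta_ra)m[\xi,r-1]$, and $a$ is a contraction. It remains to bound the contribution of the second term. By Cauchy–Schwarz and (1),
$$R_n\mathbb E\sum_r|\Delta_ra|^2|m[\xi,r-1]|^2
\le\Big(R_n^3\,\mathbb E\sum_r|\Delta_ra|^4\Big)^{1/2}\Big(R_n^{-1}\mathbb E\sum_r|m[\xi,r-1]|^4\Big)^{1/2}\le C\|m\|^2.\qquad∎$$

## 3. Random vectors

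The trace $\tau_n$ is the normalized trace of a block-diagonal representation of $\mathcal A_n$ of dimension $d_n$, where $d_0=2$ and $d_n=4|\Xi_n|(R_n-1)$. Thus $d_n\le2^{C(n+1)^2}$, $\dim\mathcal A_n\le d_n^2$, and $\|a\|_\infty\le\sqrt{d_n}\|a\|_2$ on $\mathcal A_n$.

Let $D_0$ be a large even integer, and let $D_n$ be the least multiple of $d_n$ with $D_n\ge D_{n-1}^{20}$. Then $D_n\le2D_{n-1}^{20}$. Every fixed polynomial in $d_n$, $\delta_n^{-1}$ and $\log D_n$ is $D_n^{o(1)}$, where $o(1)\to0$ as $D_0\to\infty$, uniformly in $n$. We fix $D_0$ large enough for the finitely many estimates of this kind used below.

Repeating the representation, let $\mathcal A_n$ act on $H_n=\mathbb R^{D_n}$. We write $\tau_n$ also for the normalized trace on all operators on $H_n$. Let $\gamma_n$ be a centered Gaussian vector in $H_n$ with covariance $D_n^{-1}I$.

Take disjoint index sets $G_n$, with $G_0=\varnothing$ and $|G_n|=D_n^5$ for $n\ge1$. Put $J_n=G_n\cup G_{n+1}$, so $|J_n|\le CD_n^{100}$. We shall choose $w_\alpha^n\in H_n$ for $\alpha\in J_n$ and set
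$$g_\alpha=w_\alpha^{n-1}+w_\alpha^n\in H_{n-1}\oplus H_n\qquad(\alpha\in G_n).$$

**Lemma 3.1.** *The vectors can be chosen computably, and independently of $\mathcal T$, so that the following hold.*

**(R1)** *For $a,b\in\mathcal A_n$ and $\alpha,\beta\in J_n$,*
$$|\langle aw_\alpha^n,bw_\beta^n\rangle-\mathbf 1_{\alpha=\beta}\,\tau_n(b^*a)|\le D_n^{-2/5}\|a\|_2\|b\|_2.$$

**(R2)** *For nonempty $G\in\{G_n,G_{n+1}\}$ and $v\in\{2,4\}$,*
$$|\operatorname{av}_{\alpha\in G}(w_\alpha^n)^{\otimes v}-\mathbb E\gamma_n^{\otimes v}|\le|G|^{-2/5}.$$
*For $n\ge1$, also $|\operatorname{av}_{\alpha\in G_n}w_\alpha^{n-1}\otimes w_\alpha^n|\le |G_n|^{-2/5}=D_n^{-2}$.*

**(R3)** *Let $n\ge1$, and let $A:H_{n-1}\oplus H_n\to H_n$ be linear with $\|A\|_\infty\le\delta_n^{-1}$. Suppose that for each $j\in G_n$ there are $a_{j\alpha}\in\mathcal A_n$ $(\alpha\in J_n)$, at most $2N_{n+1}$ of them nonzero, such that*
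$$\|a_{j\alpha}\|_2\le1,\qquad\Big|Ag_j-\sum_\alpha a_{j\alpha}w_\alpha^n\Big|\le\delta_n.$$
*Then $A|_{H_n}$ is within $10\delta_n$ of $\mathcal A_n$ in $\|\cdot\|_2$.*

*Proof.* Suppose the earlier levels have been chosen. Take the $w_\alpha=w^n_\alpha$ to be independent copies of $\gamma_n$, and write $D=D_n$, $\delta=\delta_n$.

For (R1), first let $a,b$ belong to an orthonormal basis of $(\mathcal A_n,\|\cdot\|_2)$. The expression inside the absolute value is a centered Gaussian polynomial of degree two, with standard deviation at most $D^{-1/2+o(1)}$. All moments of such polynomials are equivalent. By Markov's inequality for a fixed high moment, it exceeds $D^{-2/5}d_n^{-2}$ in modulus with probability at most $D^{-300}$. A union bound and bilinearity give (R1) with probability at least $0.9$.

Each tensor in (R2) has mean square norm at most $C/|G|$, where $G$ is the set averaged over. By Chebyshev's inequality, (R2) holds with probability at least $0.9$.

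Suppose that (R1) holds and (R3) fails. Put $k=2N_{n+1}$. By (R1), $|aw_\alpha|\le2\|a\|_2$ and $|g_j|\le2$. Replace $A$ by a point of a fixed $\delta/4$-net of its operator-norm ball. Replace the nonzero $a_{j\alpha}$ by points of a fixed $\delta/(4k)$-net of the unit ball of $(\mathcal A_n,\|\cdot\|_2)$. The errors in (R3) are now at most $2\delta$, and the distance from $A|_{H_n}$ to $\mathcal A_n$ exceeds $9\delta$.

Join distinct $j,\alpha\in G_n$ whenever $a_{j\alpha}\ne0$. This graph has average degree at most $2k$, so by Turán's theorem it has an independent set $L$ of size $D^2$. By the volume bound for nets, there are at most $\exp(D^{2+o(1)})$ possibilities for the data $A$, $L$, $(a_{j\alpha})_{j\in L,\alpha\in J_n}$.

Fix such data and condition on the $w_\alpha$ with $\alpha\notin L$. The inequalities for $j\in L$ become independent events
$$|B_jw_j+z_j|\le2\delta,\qquad B_j=A|_{H_n}-a_{jj},$$
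with $z_j$ fixed. The left side has second moment at least $\|B_j\|_2^2>81\delta^2$. As a function of a standard Gaussian vector, it has Lipschitz constant at most $\|B_j\|_\infty D^{-1/2}\le D^{-1/2+o(1)}$. Its mean is therefore at least $8\delta$, by the Gaussian Poincaré inequality. By Gaussian concentration, each event has probability at most $\exp(-D^{1/2})$.

The probability that (R1) holds and (R3) fails is thus at most $\exp(D^{2+o(1)}-D^{5/2})<0.1$. Hence suitable vectors exist.

Finally, (R1)–(R3) are first-order conditions over the real field, with the previously chosen coordinates as parameters. By Tarski's theorem we can inductively find real algebraic solutions by an effective search. ∎

## 4. The space and its bases

Put $q=1000$ and $p=q/(q-1)$, so that $|J_n|^{1/q}\le CD_n^{1/10}$. By (R1) and Hölder's inequality, for $a_\alpha\in\mathcal A_n$,
$$\Big|\sum_{\alpha\in J_n}a_\alpha w_\alpha^n\Big|^2\le\sum_\alpha\|a_\alpha\|_2^2+CD_n^{-1/5}\Big(\sum_\alpha\|a_\alpha\|_2^p\Big)^{2/p}.\tag{3}$$

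Let $H$ be the Hilbert sum of the $H_n$, with coordinate projections $E_n$. Let $Y$ be the space of families $y=((h_n),(y_\alpha))$, with $h_n\in H_n$ and $y_\alpha\in\mathcal M_n$ for $\alpha\in G_n$, for which
$$\|y\|^2=\sum_n\delta_n^{-2}|h_n|^2+\sum_ns_n(y)^2<\infty,\qquad s_n(y)=\Big(\sum_{\alpha\in G_n}\|y_\alpha\|^p\Big)^{1/p}.$$
For $\alpha\in J_n$, write $y_\alpha^n$ for the $\mathcal A_n$-component of $y_\alpha$. Define $\Theta:Y\to H$ by
$$E_n\Theta y=h_n+\sum_{\alpha\in J_n}y_\alpha^nw_\alpha^n.$$
It is bounded by (3).

**Definition.** $X=X_{\mathcal T}$ is $\Theta(Y)$ with the quotient norm.

By Day's theorem [D], $\ell^v$-sums $(1<v<\infty)$ of spaces with a common modulus of convexity are uniformly convex. Hence $Y$ and its quotient $X$ are uniformly convex. The span of the $H_n$ is dense in $X$, and
$$|x|\le C\|x\|\quad(x\in X),\qquad \|h\|\le\delta_n^{-1}|h|\quad(h\in H_n),\qquad\|g_\alpha\|\le\sqrt2.\tag{4}$$

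**Lemma 4.1.** *The following operators have norm at most $C$ on $X$:*

- (i) *$\bigoplus_n\widehat\phi_n$, for any admissible sequence $(\phi_n)$;*
- (ii) *$\bigoplus_nz_ne_n$, where $e_n\in\mathcal A_n$ is an orthogonal projection with $\tau_n(e_n)\le2/N_n$, and $z_n$ is any contraction on $H_n$.*

*Proof.* By Lemma 2.1, the operator in (i) lifts, coordinate by coordinate, to an operator of norm at most $C$ on $Y$.

For (ii), Hölder's inequality gives $\|e_ny_\alpha^n\|_2\le\|e_n\|_4\|y_\alpha^n\|_4\le2\delta_n\|y_\alpha\|$. By (3),
$$|z_ne_nE_n\Theta y|\le|h_n|+C\delta_n(s_n(y)+s_{n+1}(y)).$$
Now represent the image using only the $h$-coordinates of $Y$. ∎

**The FDD.** For $j\ge0$, let $\phi_n=1$ for $n<j$, let $\phi_j$ be the indicator of the minus half, and let $\phi_n=0$ for $n>j$. This sequence is admissible. Denote the resulting operator by $Q_j$, and put $Q_{-1}=0$.

The $Q_j$ are increasing finite-rank orthogonal projections of $H$. They are uniformly bounded on $X$, and their ranges have dense union, so they define an FDD. For signs $\varepsilon_j$, the operator $\sum_j\varepsilon_j(Q_j-Q_{j-1})$ comes from the admissible sequence in which $\phi_n$ equals $\varepsilon_n$ on the minus half and $\varepsilon_{n+1}$ on the plus half. The FDD is therefore unconditional.

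**The presentation.** Present $X$ by the standard unit vectors of the $H_n$. Let $x=\Theta y\in H_0\oplus\cdots\oplus H_n$ and let $k\ge1$. For some $j\in(n,n+k]$,
$$\delta_j^{-2}|h_j|^2+s_j(y)^2+s_{j+1}(y)^2\le2\|y\|^2/k.$$
Apply the lift of $Q_j$ to $y$. This multiplies these three terms by at most $C$, leaves all earlier terms unchanged, and kills all later ones. The result still represents $x$.

Consequently, restricting to representations that use only $h_l$ and $G_l$ for $l\le n+k+1$ changes $\|x\|^2$ by a factor of at most $1+C/k$. In the restricted problem the $h_l$ are determined by $x$ and the $y_\alpha$. So we are minimizing a $\mathcal T$-computable function over a finite-dimensional box with computable bounds. The presentation is thus computable from $\mathcal T$, uniformly.

**Branches give bases.** Fix an edge $i=\operatorname{par}(j)$. For $t\in\{0\}\cup I_j$, put
$$\phi_i=\mathbf 1\{\omega_i\in(0,t]\times\{+\}\},\qquad
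\phi_n=\mathbf 1\{\omega_i\le t\}\ \ (i<n<j),\qquad
\phi_j=\mathbf 1\{\omega_j\in(0,t]\times\{-\}\},$$
and put $\phi_n=0$ otherwise. For $i<n\le j$,
$$\phi_n\circ\lambda=\mathbf 1\{\omega_i\le t\},\qquad\phi_{n-1}\circ\rho=\mathbf 1\{\lceil\omega_i\rceil\le t\}.$$
At $n=j$ this uses $i=\operatorname{par}(j)$. For all other $n$, both compositions vanish. The sequence is therefore admissible.

The corresponding operators $U_t$ are uniformly bounded on $X$. They are orthogonal projections increasing from $0$ to $Q_j-Q_i$. Each increment $U_{t+1/N_j}-U_t$ has the form $\bigoplus_ne_n$ with $\tau_n(e_n)\le2/N_n$.

Choose an orthonormal basis of each $e_nH_n$, and list these vectors increment by increment. This gives a basis of $(Q_j-Q_i)X$. The orthogonal projection onto any initial segment has the form $U_t+\bigoplus_nz_ne_n$, so it has norm at most $C$ on $X$.

Now start with an orthonormal basis of $Q_0X$, whose initial projections are bounded by Lemma 4.1(ii). Append the bases just constructed along a path from the root. Every subsequent partial-sum projection has the form $Q_i+U_t+\bigoplus_nz_ne_n$, so the bound does not depend on the length of the path.

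The finite path from $0$ to $j$ gives a basis of $Q_jX$, which proves part 1 of the Theorem. A branch gives a basis of $X$. All the projections have explicit algebraic entries, so this basis is computable from $\mathcal T$ and the branch. This proves the "if" directions of parts 2 and 3.

## 5. All operators come approximately from the model

For a bounded operator $T$ on $X$, let $T_n=E_nT|_{H_n}$. Let $\pi_n(T)$ be the orthogonal projection of $T_n$ onto $\mathcal A_n$ for the norm $\|\cdot\|_2$. By (4), $\|T_n\|_\infty\le C\delta_n^{-1}\|T\|$. Hence
$$\|\pi_n(T)\|_2\le C\delta_n^{-1}\|T\|\sqrt{\operatorname{rank}(T)/D_n}.\tag{5}$$

**Proposition 5.1.** *Let $\|S\|,\|T\|\le1$ and $n\ge1$.*

- (a) *There is $m=(m',m'')\in\mathcal M_n$ with $\|m\|\le C$ and $\|m'-\pi_{n-1}(T)\|_2+\|m''-\pi_n(T)\|_2\le C\delta_n$.*
- (b) *$\|T_n-\pi_n(T)\|_2\le C\delta_n$.*
- (c) *$\|\pi_n(ST)-\pi_n(S)\pi_n(T)\|_1\le C\delta_n$.*

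The proof occupies this section.

**Sparse representations.** Every $x\in X$ has a representation $x=\Theta y$ with $\|y\|\le C\|x\|$ and at most $N_l$ nonzero $y_\alpha$ in each $G_l$.

Indeed, take a nearly optimal representation and keep the $N_l$ largest terms in $G_l$. The squared norms of the others sum to at most $N_l^{1-2/p}s_l(y)^2\le\delta_l^2s_l(y)^2$. By (3), their contributions to $H_{l-1}$ and $H_l$ have Euclidean norm at most $C\delta_ls_l(y)$. Absorb these contributions into $h_{l-1}$ and $h_l$.

Fix such representations
$$Tg_j=\Theta y_j,\qquad y_j=((h_{jl}),(y_{j\alpha})),\qquad\|y_j\|\le C\qquad(j\in G_n).$$

**Proof of (a) and (b).** Put $m=\operatorname{av}_jy_{jj}$, so $\|m\|\le C$. Let $l\in\{n-1,n\}$ and $b\in\mathcal A_l$ with $\|b\|_2\le1$. By (R1) and Hölder's inequality,
$$|\langle Tg_j,bw_j^l\rangle-\tau_l(b^*y_{jj}^l)|\le C\delta_l+CD_l^{-2/5}|J_l|^{1/q}\le C\delta_n.$$
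The restriction of $b^*E_lT$ to $H_{n-1}\oplus H_n$ has unnormalized Hilbert–Schmidt norm at most $D_n^{1/2+o(1)}$. So (R2) gives
$$|\operatorname{av}_j\langle Tg_j,bw_j^l\rangle-\tau_l(b^*T_l)|\le D_n^{-1}.$$
Combining these estimates and taking the supremum over $b$ proves (a).

For (b), apply (R3) to the restriction of $cE_nT$, where $c>0$ is a small absolute constant. ∎

For (c) we must control what $T$ sends to higher levels and $S$ brings back. The next lemma shows that this part of $T$ is bounded on a typical Gaussian vector.

**Lemma 5.2.** *There is a linear map $V:H_n\to X$ such that $E_lV=0$ for $l<n$, $E_lV=E_lT|_{H_n}$ for $l>n$, and $\mathbb E\|V\gamma_n\|^2\le C$.*

*Proof.* Put $M=|G_n|$.

*Step 1: expansions that avoid a small set of indices.* Let $\widetilde g_j=\sqrt{D_{n-1}}\,w_j^{n-1}+\sqrt{D_n}\,w_j^n$. By (R2), every unit vector $u\in H_{n-1}\oplus H_n$ satisfies
$$\operatorname{av}_j\langle\widetilde g_j,u\rangle^2\ge3/4,\qquad\operatorname{av}_j\langle\widetilde g_j,u\rangle^4\le C.$$
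By Cauchy–Schwarz there is an absolute $\kappa>0$ such that $\sum_{j\in L}\langle\widetilde g_j,u\rangle^2\ge M/2$ whenever $L\subseteq G_n$ and $|L|\ge(1-\kappa)M$.

For such $L$, the map $c\mapsto\sum_{j\in L}c_j\widetilde g_j$ has a linear right inverse of norm at most $\sqrt{2/M}$. Applying it to $\sqrt{D_n}\,x$ gives linear functionals $c_j^L$ on $H_n$ with
$$x=\sum_{j\in L}c_j^L(x)g_j\qquad(x\in H_n).$$
The Gaussian vector $(c_j^L(\gamma_n))_{j\in L}$ has covariance at most $2I/M$. Add an independent Gaussian vector to reach that covariance, and apply Jensen's inequality and type 2. For vectors $z_j$ in a Hilbert space or in any $\mathcal M_l$, this gives
$$\mathbb E\Big\|\sum_{j\in L}c_j^L(\gamma_n)z_j\Big\|^2\le\frac CM\sum_{j\in L}\|z_j\|^2.\tag{6}$$

*Step 2: decomposing the higher levels.* For $l>n$, let $B_l$ be the set of $\alpha\in J_l$ such that $y_{j\alpha}\ne0$ for some $j\in G_n$. Then $|B_l|\le2N_{l+1}M\le D_l^{1/4+o(1)}$. By (R1),
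$$\tfrac12\sum_{\alpha\in B_l}\|a_\alpha\|_2^2\le\Big|\sum_{\alpha\in B_l}a_\alpha w_\alpha^l\Big|^2\le2\sum_{\alpha\in B_l}\|a_\alpha\|_2^2.$$
Thus $H_l$ is the direct sum of the spaces $\mathcal A_lw_\alpha^l$ $(\alpha\in B_l)$ and the orthogonal complement of their sum. Give this last summand the index $*$. The associated projections $\Pi_{l\alpha}$ satisfy
$$C^{-1}|h|^2\le\sum_{\alpha\in B_l\cup\{*\}}|\Pi_{l\alpha}h|^2\le C|h|^2.\tag{7}$$

*Step 3: a separate expansion for each summand.* For $\alpha\in\bigcup_{l>n}G_l$, put
$$\mu_\alpha=\operatorname{av}_j\|y_{j\alpha}\|,\qquad L_\alpha=\{j\in G_n:\|y_{j\alpha}\|\le\mu_\alpha/\kappa\}.$$
By Markov's inequality, $|L_\alpha|\ge(1-\kappa)M$. Put $L_*=G_n$. For these $\alpha$, for $l>n$ and for $x\in H_n$, define
$$y_\alpha(x)=\sum_{j\in L_\alpha}c_j^{L_\alpha}(x)y_{j\alpha},\qquad
h_l(x)=\sum_{\alpha\in B_l\cup\{*\}}\ \sum_{j\in L_\alpha}c_j^{L_\alpha}(x)\Pi_{l\alpha}h_{jl}.$$
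Let $y(x)$ be the family with these coordinates and all others zero. Compute each $\Pi_{l\alpha}E_lTx$ using the expansion of $x$ over $L_\alpha$, and sum over $\alpha$. The result is
$$E_lTx=h_l(x)+\sum_{\alpha\in J_l}y_\alpha^l(x)w_\alpha^l\qquad(l>n).$$

By (6) and (7), $\mathbb E|h_l(\gamma_n)|^2\le C\operatorname{av}_j|h_{jl}|^2$. By (6) and the choice of $L_\alpha$, $\mathbb E\|y_\alpha(\gamma_n)\|^2\le C\mu_\alpha^2$. Minkowski's inequality, first in $L^{2/p}$ and then in $\ell^p$, yields
$$\mathbb E\,s_l(y(\gamma_n))^2\le C\Big(\sum_{\alpha\in G_l}\mu_\alpha^p\Big)^{2/p}\le C\operatorname{av}_js_l(y_j)^2.$$
Summing over $l$ gives $\mathbb E\|y(\gamma_n)\|^2\le C\operatorname{av}_j\|y_j\|^2\le C$.

In particular, the linear subspace $\{x\in H_n:y(x)\in Y\}$ has full Gaussian measure, so it equals $H_n$. Take $Vx=\Theta y(x)$. ∎

For $u\in H_n$, let $\|u\|_*$ be the norm of the functional $\langle\cdot,u\rangle$ on $X$.

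**Lemma 5.3.** *For every operator $B$ on $H_n$,*
$$(\mathbb E\|B\gamma_n\|_*^2)^{1/2}\le\delta_n\|B\|_2+D_n^{-1/3}\|B\|_\infty.$$

*Proof.* Let $(a_i)$ be an orthonormal basis of $(\mathcal A_n,\|\cdot\|_2)$. The definition of $X$ gives
$$\|u\|_*\le\delta_n|u|+2\Big(\sum_{\alpha\in J_n}\Big(\sum_i|\langle a_iw_\alpha^n,u\rangle|\Big)^q\Big)^{1/q}.$$
For $u=B\gamma_n$, each inner product is Gaussian with standard deviation at most $2\|B\|_\infty D_n^{-1/2}$. The second term therefore has $L^q$-norm at most
$$C|J_n|^{1/q}d_n^2D_n^{-1/2}\|B\|_\infty\le D_n^{-1/3}\|B\|_\infty.\qquad∎$$

**Proof of (c).** Put $E_{<n}=\sum_{l<n}E_l$. Comparing levels shows that
$$T|_{H_n}=V+(T_n-E_nV)+E_{<n}T|_{H_n}.$$
Consequently,
$$(ST)_n-S_nT_n=E_nSV-S_nE_nV+E_nSE_{<n}T|_{H_n}.$$
The last term has rank at most $2D_{n-1}$ and, by (4), operator norm at most $C\delta_n^{-2}$. Its normalized trace norm is thus at most $C\delta_n$.

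For the other two terms, let $z$ be a contraction on $H_n$. Then
$$\tau_n(z^*E_nSV)=\mathbb E\langle SV\gamma_n,z\gamma_n\rangle,\qquad
\tau_n(z^*S_nE_nV)=\mathbb E\langle V\gamma_n,S_n^*z\gamma_n\rangle.$$
Parts (a) and (b) give $\|S_n\|_2\le C$, and we know $\|S_n\|_\infty\le C\delta_n^{-1}$. By Lemmas 5.2 and 5.3 and Cauchy–Schwarz, both traces have modulus at most $C\delta_n$. Trace duality now gives $\|(ST)_n-S_nT_n\|_1\le C\delta_n$.

Finally, apply (b) to $S$, $T$ and $ST$, and use $\|AB\|_1\le\|A\|_2\|B\|_2$. ∎

## 6. Bases give branches

Suppose that $X$ has a basis, with partial-sum projections $0=P_0,P_1,\ldots$ of norm at most $K$. In this section the constants in $O(\cdot)$ depend only on $K$, and $n\ge2$.

Let $F_{n,t}$ be the scalar part of $\pi_n(P_t)$. Obtain $f_{n,t}$ by rounding it to a nearest point of $\{0,1\}$. For every $z\in\mathbb C$,
$$\operatorname{dist}(z,\{0,1\})\le2|z^2-z|.\tag{8}$$
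Since $P_t^2=P_t$, Proposition 5.1(c) gives $\mathbb E|F_{n,t}-f_{n,t}|=O(\delta_n)$.

**Lemma 6.1.** *There are $\{0,1\}$-valued dictators $\phi_{n,t}$ such that*
$$\mathbb E|F_{n,t}-\phi_{n,t}|=O(4^{-n}),\tag{9}$$
$$\mathbb P(\phi_{n,t}\circ\lambda\ne\phi_{n-1,t}\circ\rho)=O(2^{-n})\qquad(n\ge3).\tag{10}$$

*Proof.* Fix $t$ and omit it from the notation.

*Step 1: rank is constant along most test paths.* Let $e=(\pi_{n-1}(P_t),\pi_n(P_t))$, and let $m$ be its approximant from Proposition 5.1(a). That proposition, (1), and the definition of the norm of $\mathcal M_n$ give
$$\mathbb E_\xi\sum_r|(e^2-e)[\xi,r]|+\mathbb E_\xi\sum_r|(e-m)[\xi,r]|+\mathbb E_\xi\sum_r|\Delta_rm|^2=O(R_n\delta_n+R_n^{-1})=O(R_n^{-1}).$$
So, outside a set of tests of probability $O(R_n^{-1})$, all the matrices appearing here have norm at most $1/100$.

Consider a test outside that set. By (8), both eigenvalues of each $e[\xi,r]$ are within $1/50$ of $\{0,1\}$. Successive traces differ by at most $3\sqrt2/100$. Hence the number of eigenvalues near $1$ does not depend on $r$.

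Compare $r=0$ with $r=R_n$. For each fixed test type $k$, the appropriate identity below fails with probability at most $\varepsilon=O(n/R_n)$:
$$f_n(\omega)+f_n(\omega')=f_n(\zeta)+f_n(\zeta')\qquad(k\le n),\tag{11}$$
$$f_{n-1}(\rho\omega)+f_{n-1}(\rho\omega')=f_n(\zeta)+f_n(\zeta')\qquad(k=n+1).\tag{12}$$

*Step 2: the swap tests force a dictator.* Fix $k\le n$. Write $f=f_n$ as $f(x,y)$, where $x$ is coordinate $k$ and $y$ consists of the others. By (11), there is a point $(x',y')$ such that
$$f(x,y)+f(x',y')=f(x,y')+f(x',y)$$
outside a set of $(x,y)$ of probability $\varepsilon$. Replacing $f$ by $1-f$ if necessary, assume $f(x',y')=0$.

The identity fails whenever both terms on the right equal $1$. These terms are independent, so one of them equals $1$ with probability at most $\sqrt\varepsilon$. Thus, outside probability $2\sqrt\varepsilon$, $f$ agrees either with a Boolean function of $x$ or with a Boolean function of $y$.

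If the first case occurs for some $k$, then $f$ is close to a dictator. Otherwise, resampling any single coordinate changes $f$ with probability at most $4\sqrt\varepsilon$. Resampling the coordinates in turn then shows that $f$ is constant outside probability $4(n+1)\sqrt\varepsilon$. Since $n\sqrt{n/R_n}=O(4^{-n})$, both cases give (9).

*Step 3: the link tests match consecutive dictators.* For a link test, every dictator $\phi$ satisfies $\phi(\zeta)+\phi(\zeta')=\phi(\lambda\omega)+\phi(\lambda\omega')$. Put $\chi=\phi_n\circ\lambda-\phi_{n-1}\circ\rho$. By (12), Step 2 and the density bounds of Section 2,
$$\mathbb P(\chi(\omega)+\chi(\omega')\ne0)=O(4^{-n}).$$
By independence, $\mathbb P(\chi=1)^2+\mathbb P(\chi=-1)^2=O(4^{-n})$. This proves (10). ∎

Let $a_n(t)$ and $b_n(t)$ be the means of $\phi_{n,t}$ on the minus and plus halves. Because $\phi_{n,t}$ is a dictator, $\mathbb E(\phi_{n,t}\circ\lambda)=a_n(t)$. Also $\mathbb E(\phi_{n-1,t}\circ\rho)=b_{n-1}(t)$. So (10) gives
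$$|a_n(t)-b_{n-1}(t)|=O(2^{-n}).\tag{13}$$
Call $t$ *active at level $n$* if $\mathbb E\phi_{n,t}\in[0.1,0.9]$. In that case $\phi_{n,t}$ is nonconstant, so it depends on a unique coordinate.

**Claim 1.** *For all large $n$, there is a time $t_n$ with $|b_n(t_n)-\frac12|\le0.05$. This time is active at level $n$, and all times active at level $n$ use the same coordinate $\sigma(n)$.*

We have $F_{n,0}=0$, and $F_{n,t}\to1$ as $t\to\infty$. Since $P_{t+1}-P_t$ has rank one, (5) and (9) show that $b_n(t)$ moves from near $0$ to near $1$ in steps of size $O(4^{-n})$. This gives $t_n$, and $\mathbb E\phi_{n,t_n}\in[0.225,0.775]$.

For $s<t$, the operator $P_t-P_s$ is a projection of norm at most $2K$. By Proposition 5.1(c) and (8), $F_{n,t}-F_{n,s}$ is within $O(\delta_n)$ in $L^1$ of a Boolean function. Therefore
$$\mathbb P(\phi_{n,s}=1,\ \phi_{n,t}=0)=O(4^{-n}).$$
If $s,t$ were active with different coordinates, independence would make this probability at least $0.01$. That is impossible for large $n$.

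**Claim 2.** *For all large $n$, if $\sigma(n)<n$ then $\sigma(n-1)=\sigma(n)$, and if $\sigma(n)=n$ then $\sigma(n-1)=\operatorname{par}(n)$.*

Take $t=t_{n-1}$. By (13), it is active at both levels. The function $\phi_{n-1,t}\circ\rho$ depends only on $\omega_{\sigma(n-1)}$ and has mean in $[0.45,0.55]$. The function $\phi_{n,t}\circ\lambda$ depends only on $\omega_{\sigma(n)}$ if $\sigma(n)<n$, and only on $\omega_{\operatorname{par}(n)}$ if $\sigma(n)=n$. If the two coordinates differed, the functions would disagree with probability at least $0.45$. This contradicts (10).

**Claim 3.** *$\sigma(n)=n$ for infinitely many $n$.*

Otherwise choose $n$ so large that $\sigma(l)<l$ for all $l>n$, and that the error bounds in (13) for $l>n$ sum to less than $0.01$. Fix $t=t_n$.

We show inductively that, for $l\ge n$, $|b_l(t)-b_n(t)|$ is at most the sum of those bounds up to level $l$. If this holds at $l-1$, then (13) gives $a_l(t)\in[0.44,0.56]$, so $t$ is active at level $l$. Since $\sigma(l)<l$, the function $\phi_{l,t}$ does not depend on the sign. Hence $b_l(t)=a_l(t)$, which completes the induction.

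Thus $b_l(t)\ge0.44$ for all $l\ge n$. But $P_t$ has finite rank, so (5) and (9) give $b_l(t)\to0$ as $l\to\infty$. This contradiction proves the claim.

**The branch.** List the sufficiently large fixed points of $\sigma$ as $j_1<j_2<\cdots$. By Claim 2, $\sigma$ equals $j_i$ throughout $[j_i,j_{i+1})$, and $\operatorname{par}(j_{i+1})=j_i$. Prepending the path from $0$ to $j_1$ gives a branch. This completes part 2 of the Theorem.

**Computing the branch.** Let $\mathcal T$ be computable, and suppose an oracle computes the basis. Fix an integer bound $K$ for its basis constant. The oracle computes $P_tx$ by searching for a finite combination of basis vectors close to $x$ and truncating it. By (4), it therefore computes $F_{n,t}$ uniformly in $n,t$.

For large $n$, search for a time $t$ and a Boolean dictator $\psi$ with
$$\mathbb E\psi\in[0.2,0.8],\qquad\mathbb E|F_{n,t}-\psi|<0.01.$$
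The search succeeds by Claim 1 and (9). Any pair found satisfies $\mathbb P(\psi\ne\phi_{n,t})<0.02$. Hence $t$ is active, and independence forces $\psi$ to use the coordinate $\sigma(n)$. So the oracle computes $\sigma(n)$ for all large $n$, and hence a branch. This completes part 3.

**Complex scalars.** Use the complexification of $X$, with
$$\|x+iy\|^2=\frac1{2\pi}\int_0^{2\pi}\|x\cos\theta-y\sin\theta\|^2\,d\theta.$$
It is computable from $\mathcal T$, and it is uniformly convex because it embeds isometrically in $L^2(X)$. The FDD and the bases of Section 4 carry over.

A complex operator has the form $T'+iT''$, with $T',T''$ operators on $X$ of comparable norm and at most twice its rank. Extend $\pi_n$ complex-linearly. Then (5) and Proposition 5.1 hold with larger constants. The arguments of this section apply unchanged, since (8) holds in $\mathbb C$. The Theorem is proved. ∎

## 7. The exponent problem as a basis problem

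**Proposition 7.1.** *Let $1<p<2$, and fix a computable presentation of $L^p[0,1]$. An oracle computes a Schauder basis of this presentation if and only if it computes $p$.*

*Proof.* For computable $p$, every computable presentation of $L^p[0,1]$ is computably isometric to the standard one [CMS]. By relativization, an oracle for $p$ computes an image of the Haar basis.

Conversely, suppose the oracle computes a basis. Put $r=p/(p-1)$ and fix a rational $s_0\in(2,r)$. Let $Z_N$ be the dual of the span of the first $N$ basis vectors. The oracle computes the norms of the $Z_N$. The adjoints of the partial-sum projections identify them, with uniformly bounded distortion, with increasing subspaces of $L^r$. By reflexivity, these subspaces have dense union.

Since $L^r$ contains $\ell^r$, there is a constant $K$ for which the following search succeeds for every $k$. Find $N$, a rational $s>s_0$, and $k$ rational vectors of $Z_N$ that are equivalent to the unit basis of $\ell^s_k$ with constant less than $K$. Let $x_1,\ldots,x_k$ be their images in $L^r$. Implied constants below are independent of $k$ and $s$.

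Since $L^r$ has cotype $r$, we have $k^{1/r}\lesssim k^{1/s}$. For the reverse estimate we use an argument from [JMST]. Take independent symmetric $\varepsilon_j\in\{0,\pm1\}$ that are nonzero with probability $k^{-1/2}$. Rosenthal's inequality [R], applied pointwise, and Khintchine's inequality give
$$k^{1/(2s)}\lesssim\Big(\mathbb E\Big\|\sum_j\varepsilon_jx_j\Big\|^r\Big)^{1/r}
\lesssim k^{1/(2r)}+k^{-1/4}\Big\|\Big(\sum_j|x_j|^2\Big)^{1/2}\Big\|
\lesssim k^{1/(2r)}+k^{1/s-1/4}.$$
Because $s>s_0>2$, the last term can be absorbed into the left side for large $k$. Hence $|1/s-1/r|\lesssim1/\log k$. So the oracle computes $r$, and therefore $p$. ∎

Together with [XZ], this shows that for noncomputable right-c.e. $p\in(1,2)$, the space $L^p[0,1]$ is computably presentable, yet none of its computable presentations has a computable basis.
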